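# Global well-posedness at critical regularity for defocusing wave equations in two space dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p\ge7$ be odd. We prove that the defocusing wave equation with nonlinearity $\varphi^p$ on $\mathbb R^{2+1}$ is globally well-posed in the scale-invariant Sobolev space, for data of any size and without symmetry. Compactly supported data in this space scatter. In a way that resembles a scheme of Gautam [G] for linear waves in two dimensions, we first estimate a good field, obtained by removing the zero modes, and then treat it as a source in a weighted energy estimate. The argument closes because the rest of the solution feeds high frequencies at an exponentially small rate.

## 1. Introduction

This paper concerns real solutions of

$$
\partial_t^2\varphi-\Delta\varphi+\varphi^p=0\quad\text{on }\mathbb R^{2+1},\qquad(\varphi,\partial_t\varphi)|_{t=0}=(\varphi_0,\varphi_1),\tag{1.1}
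$$

where $p\ge7$ is an odd integer. The scaling symmetry of (1.1) preserves the norm of

$$
\mathcal H:=\dot H^{s}(\mathbb R^2)\times\dot H^{s-1}(\mathbb R^2),\qquad s:=1-\frac2{p-1}.
$$

Data in $\mathcal H$ generally have infinite energy, and no known conservation law controls this norm.

**Theorem 1.1** (Main theorem, rough version). *Equation (1.1) is globally well-posed in $\mathcal H$. If the data are compactly supported, the solution scatters in $\mathcal H$, and its late-time rescalings converge to a multiple of $(t^2-|x|^2)_+^{-1/2}$.*

Theorem 3.1 gives the full statement.

**Remark 1.2** (The conjecture). Defocusing wave equations with a power between the conformal and the energy-critical one are conjectured to be globally well-posed and to scatter for all data in the critical space. See [DLMM, §1] for the formulation in three dimensions. In dimension $d$, the open range $1+\frac4{d-1}<p<1+\frac4{d-2}$ contains odd integers only when $d=2$. Theorem 1.1 therefore settles the global well-posedness part of the conjecture for every polynomial power in that range. The regularity is optimal, since (1.1) is ill-posed below $s$ [CCT].

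**Remark 1.3** (What is not proved). We do not prove scattering for arbitrary data in $\mathcal H$, and our bounds depend on the profile of the data as well as on the norm. The proof uses the analyticity of $\varphi\mapsto\varphi^p$, so it does not cover other real powers.

**Remark 1.4** (Comparison with [G]). In two dimensions, a zeroth-order term with the critical coefficient $-1/4$ destroys the Morawetz estimate. It also destroys the $r$-weighted estimates for every power of $r$ except the first. Gautam applies a derivative that annihilates the offending zero mode, estimates the resulting good field, and uses it as a controlled source in weighted estimates for the original field. Faster decay is then obtained by writing a function as a time derivative.

Our argument for a rough nonlinear problem resembles this scheme, with the generator of dilations as the time derivative. The individual estimates differ from those of [G], and we prove them here.

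### 1.1. Related results

#### 1.1.1. Data without symmetry

The local theory in $\mathcal H$ is due to Lindblad and Sogge [LS]. Kenig, Ponce and Vega [KPV] obtained global solutions below the energy space by Bourgain's Fourier truncation method [B]. Such results leave a gap above the critical regularity. For the cubic equation in three dimensions, where the critical index is $1/2$, the threshold is $3/4$ in [KPV] and $13/18$ in [R].

Dodson, Lawrie, Mendelson and Murphy [DLMM] proved global existence and scattering in three dimensions for $3<p<5$, assuming that the critical norm stays bounded. For Schrödinger equations, regularities arbitrarily close to the critical one were reached recently in [SZ, N]. For data of finite weighted energy, decay and scattering for (1.1) are known; see [WY] and its references.

#### 1.1.2. Radial data

Dodson [D1, D2] proved the conjecture for radial data in three dimensions. Radial exterior problems are treated in [L, X]. Dodson's proofs use radial Strichartz estimates and the Morawetz estimate, neither of which is available here. We know of no published large-data result for (1.1) in $\mathcal H$, even for radial data.

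#### 1.1.3. Techniques

Hyperbolic coordinates were used for related purposes by Tataru [Ta] and Dodson [D1]. Estimating the Duhamel term by the flux through light cones goes back to Jörgens [J]. We prove our linear estimates by analytic interpolation, as in [St]; related estimates with Morrey–Campanato weights appear in [KS].

We also use the almost conserved energy of the $I$-method [CKSTT] and Tao's frequency envelopes [T]. Our high-frequency bound is similar in spirit to Dodson's long-time Strichartz estimates [D3]. Exponentially small transfer of energy in analytic systems is familiar from Nekhoroshev theory.

### 1.2. Outline of the proof

| Notation | Meaning |
|---|---|
| $\psi$ | the solution in self-similar coordinates $(\tau,\omega)\in\mathbb R\times\mathbb H^2$ |
| $N$ and $M\sim N/\log N$ | two large frequencies in the variable $\tau$ |
| $P_{>N}\psi$ | the good field |
| $U$ | the part of $\psi$ with frequencies $\lesssim N$ |
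| $w$ | a part of $\psi$ that is controlled in the complex strip of width $1/M$ |

#### 1.2.1. The weighted energy

Outside symmetry, the counterpart of the multiplier with weight $r^1$ is the classical dilation field. In self-similar coordinates, the constant $1/4$ becomes the bottom of the spectrum of $\mathbb H^2$. For $p>5$ the equation also acquires damping and a positive mass. The energy estimate then controls $\iint U^{p+1}$, as well as the flux of $U^{p+1}$ through every light cone.

#### 1.2.2. The good field

The two-dimensional propagator has a tail inside the light cone, which the flux does not control. A function of high frequency in $\tau$ is a $\tau$-derivative of any order, and this removes the tail. Consequently, a potential with bounded flux is a small perturbation at high frequencies, uniformly in time. This is proved in Section 4.

#### 1.2.3. Leakage from low frequencies

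The equation for the good field is not closed, because lower frequencies force it. In Section 5 we show that the uncontrolled part of this forcing has size $Ne^{-cN/M}$. A logarithmic separation between $M$ and $N$ makes it negligible. In Section 6 we use the good field as a source in the energy estimate for $U$.

#### 1.2.4. The choice of frequency

The separation requires the critical size $c_N$ of the data at frequency $N$ to satisfy $c_N^2\log N\ll1$. Such dyadic $N$ exist for any data, because $\sum_Nc_N^2$ converges while $\sum_N1/\log N$ diverges.

## 2. Preliminaries

### 2.1. Notation and conventions for constants

Set

$$
m=p+1,\quad\kappa=\frac m{p-1},\quad q=\frac{3(p-1)}2,\quad\nu=s-\frac12,\quad\gamma=\frac4{p-1},\quad\alpha=\frac{p-5}{p^2-1},\quad\beta=1-\frac6m .
$$

We use the following relations without comment:

$$
\gamma=2(1-s),\quad m\alpha=2\nu=1-\gamma,\quad\beta=(p-1)\alpha,\quad\alpha+\frac\beta2=\nu,\quad\alpha+1-s=\frac3m=\frac qm(1-s).
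$$

Since $p\ge7$, we also have

$$
\beta\ge\frac2m,\qquad\beta-\nu\ge2\alpha,\qquad 8\le m<q.\tag{2.1}
$$

Fix $\delta=\frac14\min(\alpha,\gamma/m)$ and a power of two $A\ge16p$. Implicit constants depend only on $p$ and on fixed cutoff functions, unless a subscript indicates otherwise. The letters $K,K',M,N$ denote powers of two that are at least $1$. We write $m'=m/p$ for the exponent dual to $m$.

### 2.2. The local theory

On any time interval containing $0$, the Strichartz estimates give

$$
\|\varphi\|_{L^q}+\||\nabla|^\nu\varphi\|_{L^6}+\|(\varphi,\partial_t\varphi)\|_{L^\infty\mathcal H}\lesssim\|(\varphi_0,\varphi_1)\|_{\mathcal H}+\||\nabla|^\nu(\partial_t^2-\Delta)\varphi\|_{L^{6/5}} .
$$

Together with the fractional Leibniz rule, they yield the following standard facts; see [LS].

**Proposition 2.1** (Local theory). *Data in $\mathcal H$ have a unique maximal solution on an interval $(T_-,T_+)$, for which the norms on the left above are finite on compact subintervals. The solution is continuous in $\mathcal H$, depends continuously on the data, and has unit speed of propagation. If $\varphi\in L^q([0,T_+)\times\mathbb R^2)$, then $T_+=\infty$ and $\varphi$ scatters forward in $\mathcal H$. This is the case for small data.*

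*The local statements also hold if the nonlinearity is multiplied by a smooth function of $t$ with values in $[0,1]$, with an existence time independent of that function. Smoothness of the data persists.*

We also use the classical fact that smooth compactly supported data and sources give global smooth solutions. It follows from the energy estimate, since (1.1) is energy-subcritical.

### 2.3. Self-similar coordinates

Write points of the cone $\Gamma=\{t>|x|\}$ as $e^\tau\omega$, with $\tau\in\mathbb R$ and $\omega\in\mathbb H^2$. The spectrum of $-\Delta_{\mathbb H^2}$ is $[\frac14,\infty)$, so we may define

$$
D=\big(-\Delta_{\mathbb H^2}-\tfrac14\big)^{1/2},\qquad\mathcal L=(\partial_\tau+\nu)^2+D^2 .
$$

If $\varphi=e^{(s-1)\tau}\psi$ and $g=e^{(s-3)\tau}G$, then $(\partial_t^2-\Delta)\varphi+\varphi^p=g$ becomes

$$
\mathcal L\psi+\psi^p=G.\tag{2.2}
$$

We write $\|\cdot\|_a$ for the norm of $L^a(\mathbb R\times\mathbb H^2)$. Since $dt\,dx=e^{3\tau}d\tau\,d\omega$, we have $\|\varphi\|_{L^q(\Gamma)}=\|\psi\|_q$.

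The retarded inverse $R$ of $\mathcal L$ is convolution in $\tau$ with $\mathbf 1_{\tau>0}\,e^{-\nu\tau}D^{-1}\sin(\tau D)$. Poisson's formula gives its kernel:

$$
\mathsf k(\tau,d)=\frac{\mathbf 1_{\tau>d}\;e^{-\nu\tau}}{2\sqrt2\,\pi\,(\cosh\tau-\cosh d)^{1/2}},\qquad d=\operatorname{dist}(\omega,\omega').\tag{2.3}
$$

**Lemma 2.2** (Smooth solutions). *Let $G\in C_c^\infty$ and $\theta\in[0,1]$. Let $\psi_\theta$ be the solution of (2.2) with source $\theta G$ that vanishes for $\tau\ll0$. Then $\theta\mapsto\psi_\theta$ is continuous into $L^2_\tau H^1$ and into $L^a$ for $2\le a<\infty$.*

*Proof.* The solution is smooth and has compact support at each time $\tau$. On bounded time intervals it depends continuously on $\theta$. Let

$$
E=\tfrac12\big(\|\partial_\tau\psi\|^2+\|D\psi\|^2+\nu^2\|\psi\|^2\big)+\tfrac1m\int_{\mathbb H^2}\psi^m,\qquad\tilde E=E+\nu\langle\psi,\partial_\tau\psi\rangle+\nu^2\|\psi\|^2,
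$$

with norms taken in $L^2(\mathbb H^2)$. Then $\tilde E\sim E\gtrsim\|\psi\|_{H^1}^2$, and $\tilde E'\le-2\nu E$ to the future of the support of $G$. Thus $E$ decays exponentially, uniformly in $\theta$. The Sobolev embedding $H^1(\mathbb H^2)\subset L^a(\mathbb H^2)$ completes the proof. ∎

### 2.4. Frequency projections

All frequencies and spectra refer to $\tau$ alone, with dual variable $\xi$. Fix an even $\chi_0\in C_c^\infty((-2,2))$ with $0\le\chi_0\le1$ and $\chi_0=1$ on $[-1,1]$. Put

$$
P_{\le K}=\chi_0(-i\partial_\tau/K),\qquad P_{>K}=1-P_{\le K},\qquad P_1=P_{\le1},\qquad P_K=P_{\le K}-P_{\le K/2}\quad(K\ge2).
$$

The symbol $\tilde P_K$ denotes any operator $\phi(-i\partial_\tau/K)$ with a fixed $\phi\in C_c^\infty(\mathbb R\setminus\{0\})$, which may change between occurrences. In particular, $\tilde P_K=K^{-j}\tilde P_K\partial_\tau^j$ for each $j\ge0$, and $P_K=\tilde P_KP_K$ for $K\ge2$.

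### 2.5. Norms

Let $h$ range over the $1$-Lipschitz functions $\mathbb H^2\to\mathbb R$. Their graphs include all forward and backward light cones. Define the flux norms

$$
\|f\|_{Y^a_K}=\sup_h\|f\|_{L^a(\{|\tau-h(\omega)|<1/K\})},\qquad\|f\|_{Y^a}=\sup_KK^{1/a}\|f\|_{Y_K^a},
$$

and the weighted norms

$$
\|f\|_{S_K}=\sup\big\{\|V^{1/2}f\|_2:V\ge0,\ \|V\|_{Y^\kappa_K}\le1\big\},\qquad\|F\|_{S_K^*}=\sup_{\|f\|_{S_K}\le1}\iint|Ff| .
$$

Each of these norms is monotone in $|f|$ and invariant under translation in $\tau$. Hence convolution in $\tau$ with an $L^1$ kernel is bounded on it. Replacing $K$ by a comparable frequency gives an equivalent norm.

The Hölder and Cauchy–Schwarz inequalities give

$$
\|f\|_m\le\|f\|_{S_K},\qquad\|F\|_{S_K^*}\le\|F\|_{m'},\qquad\|g_2\cdots g_p\|_{Y_K^\kappa}\le\prod_{j=2}^p\|g_j\|_{Y_K^m},
$$

and

$$
\iint|Vff'|\le\|V\|_{Y_K^\kappa}^{1/2}\,\|V\|_{Y_{K'}^\kappa}^{1/2}\,\|f\|_{S_K}\|f'\|_{S_{K'}} .\tag{2.4}
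$$

If $f\in L^m$ has spectrum in $\{|\xi|\lesssim K\}$, then $|f|^m\lesssim K\langle K\tau\rangle^{-10}*|f|^m$. Integrating this along the graph of $h$ gives the Bernstein inequality

$$
\|f\|_{Y^m}\lesssim K^{1/m}\|f\|_{Y^m_K}\le K^{1/m}\|f\|_m .\tag{2.5}
$$

Sources are measured in $\mathcal N:=H^{s-1}(\mathbb R;L^2(\mathbb H^2))$. The *envelope* of $G\in\mathcal N$ is defined by

$$
c_K^2=K^{-2\delta}+\sum_{K'}\min\Big(\frac K{K'},\frac{K'}K\Big)^{2\delta}(K')^{-\gamma}\|P_{K'}G\|_2^2 .
$$

It satisfies

$$
\|P_KG\|_2\le K^{1-s}c_K,\qquad K^{-\delta}\le c_K\le\max\Big(\frac K{K'},\frac{K'}K\Big)^{\delta}c_{K'},\tag{2.6}
$$

and the map $G\mapsto(c_K)$ is Lipschitz from $\mathcal N$ to $\ell^2$.

## 3. Precise statement of the main result

**Theorem 3.1** (Main theorem, precise version). *Let $p\ge7$ be odd, let $(\varphi_0,\varphi_1)\in\mathcal H$, and let $\varphi$ be the maximal solution of (1.1).*

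1. *The solution is global, and $\varphi\in L^q([-T,T]\times\mathbb R^2)$ for every $T$. The map from the data to $(\varphi,\partial_t\varphi)\in C([-T,T];\mathcal H)$ is continuous.*
2. *If the data have compact support, then $\varphi\in L^q(\mathbb R^{2+1})$, and $\varphi$ scatters in $\mathcal H$ in both time directions. Moreover $\varphi\in L^p(\mathbb R^{2+1})$, and in the sense of distributions on $\{t>0\}$,*

$$
\lim_{\lambda\to\infty}\lambda\,\varphi(\lambda t,\lambda x)=\frac1{2\pi}\Big(\langle\varphi_1,1\rangle-\iint_{t>0}\varphi^p\Big)(t^2-|x|^2)_+^{-1/2}.
$$

In Section 7 we deduce the theorem from the following estimate.

**Proposition 3.2** (A priori estimate). *There is $\epsilon=\epsilon(p)>0$ with the following property. Let $G\in C_c^\infty(\mathbb R\times\mathbb H^2)$, and suppose that for some $N\ge\epsilon^{-1}$ its envelope satisfies*

$$
c_N^2\log N\le\epsilon,\qquad\sup_{K\ge N}c_K^2\le\epsilon .\tag{3.1}
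$$

*Then the solution of (2.2) that vanishes for $\tau\ll0$ obeys $\|\psi\|_q\lesssim_N1+\|G\|_{\mathcal N}$.*

## 4. Linear estimates

Throughout this section $K\ge2$.

### 4.1. The propagator at high frequency

**Lemma 4.1** (Removal of the tail). *Let $0<\mu\le\frac12$. Suppose that the function $f$ vanishes for $x<0$ and satisfies $|(x\partial_x)^jf|\le x^{\mu-1}$ for $x>0$ and $0\le j\le10$. Then*

$$
|\tilde P_Kf(x)|\lesssim_\mu K^{1-\mu}\langle Kx\rangle^{-10}.
$$

*Proof.* Rescale to $K=1$. The function $\chi_0f$ is integrable and compactly supported, so its contribution decays rapidly. For the rest, write $\tilde P=\tilde P\partial_x^{10}$ and use $|\partial_x^{10}((1-\chi_0)f)|\lesssim\langle x\rangle^{-10}$. ∎

Put $x=\tau-d$. Since $\cosh\tau-\cosh d=2\sinh(x/2)\sinh(d+x/2)$, formula (2.3) gives

$$
|(x\partial_x)^j\mathsf k|\lesssim_j e^{-\nu d}\,x^{-1/2}\max(\tau,\sinh d)^{-1/2}\qquad(x>0).\tag{4.1}
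$$

Here $\tau\ge\max(x,d)$. Applying Lemma 4.1 with $\mu=1/m$ and with $\mu=1/2$, we find

$$
|\tilde P_K\mathsf k|\lesssim Ke^{-\nu d}\min\big\{(Kd)^{-1/m},(K\sinh d)^{-1/2}\big\}\langle K(\tau-d)\rangle^{-10}.\tag{4.2}
$$

### 4.2. Estimates in terms of the flux

**Proposition 4.2** (Flux estimates). *For $V,W\ge0$ and $F\in L^{m'}$,*

$$
\|V^{1/2}R\tilde P_KW^{1/2}\|_{L^2\to L^2}\lesssim K^\beta\|V\|_{Y_K^\kappa}^{1/2}\|W\|_{Y_K^\kappa}^{1/2},\tag{4.3}
$$

$$
\|R\tilde P_KF\|_{Y_K^m}\lesssim K^\beta(\log K)^{2/m}\|F\|_{Y_K^{m'}} .\tag{4.4}
$$

*Proof.* **Step 1: An analytic family.** Let $\rho=(m-2)/4\ge3/2$, and consider the strip $-\rho\le\operatorname{Re}z\le\frac12$. For $y>0$ put

$$
\chi_0^z(y)=\chi_0(y)\,y^{z/m},\qquad\chi_j^z(y)=\big(\chi_0(2^{-j}y)-\chi_0(2^{1-j}y)\big)\,y^z\quad(j\ge1).
$$

Let $R_j^z$ be the operator with kernel $\chi_j^z(K\tau)\,\mathsf k(\tau,d)$, and let $T^z=\tilde P_K\sum_{j\ge0}R_j^z$. Then $T^0=R\tilde P_K$. In Steps 2 and 3, implicit constants may grow polynomially in $|z|$.

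**Step 2: The line $\operatorname{Re}z=-\rho$.** The operator $\partial_\tau R_j^z$ is convolution with

$$
\frac{d}{d\tau}\Big[\chi_j^z(K\tau)\,e^{-\nu\tau}D^{-1}\sin(\tau D)\Big].
$$

We integrate the operator norm of this kernel in $\tau$, using $\|D^{-1}\sin(\tau D)\|\le\tau$ and $\|\cos(\tau D)\|\le1$. Throughout the strip, this gives

$$
\|\partial_\tau R_j^z\|_{L^2\to L^2}\lesssim K^{-1}2^{j(1+\operatorname{Re}z)}e^{-\nu2^j/(4K)} .
$$

For $j=0$ we used $|\operatorname{Re}z|/m\le1/4$. Since $\tilde P_K=K^{-1}\tilde P_K\partial_\tau$, the family $T^z$ is analytic on $L^2$ with polynomial growth, and

$$
\|T^z\|_{L^2\to L^2}\lesssim K^{-2}\qquad(\operatorname{Re}z=-\rho).\tag{4.5}
$$

The kernel of $R_j^z$ is supported in $\{d\le\tau\le2^{j+1}/K\}$. Because $h$ is $1$-Lipschitz, the values of $R_j^zF$ on $\{|\tau-h|<1/K\}$ depend only on the values of $F$ on $\{|\tau-h|<2^{j+3}/K\}$. The $L^2$ norm of $F$ on the latter set is $\lesssim2^{j/2}\|F\|_{Y_K^2}$. Hence, for $\operatorname{Re}z=-\rho$,

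$$
\|T^zF\|_{Y_K^2}\lesssim K^{-2}\sum_{j\ge0}2^{j(3/2-\rho)}e^{-\nu2^j/(4K)}\|F\|_{Y_K^2}\lesssim K^{-2}\log K\,\|F\|_{Y_K^2}.\tag{4.6}
$$

**Step 3: The line $\operatorname{Re}z=\frac12$.** By (4.1), the kernel of $\sum_{j\ge1}R_j^z$ and its $x\partial_x$-derivatives are $\lesssim K^{1/2}x^{-1/2}$. Those of $R_0^z$ are $\lesssim K^\mu x^{\mu-1}$ with $\mu=1/(2m)$. Lemma 4.1 then bounds the kernel of $T^z$ by a multiple of

$$
K\big\langle K(\tau-\tau'-\operatorname{dist}(\omega,\omega'))\big\rangle^{-10}.
$$

When either point is fixed, this function is concentrated within $1/K$ of a $1$-Lipschitz graph. Direct integration and Schur's test give

$$
\|T^zF\|_\infty\lesssim K\|F\|_{Y_K^1},\qquad\|V^{\kappa/2}T^zW^{\kappa/2}\|_{L^2\to L^2}\lesssim K\|V\|_{Y_K^\kappa}^{\kappa/2}\|W\|_{Y_K^\kappa}^{\kappa/2}.\tag{4.7}
$$

**Step 4: Interpolation.** Let $\vartheta(z)=(z+\rho)/(\rho+\frac12)$, so that $\vartheta(0)=1/\kappa=1-2/m$. First let $V,W,F$ be simple functions. Stein's interpolation theorem for $V^{\kappa\vartheta/2}T^zW^{\kappa\vartheta/2}$, with (4.5) and (4.7), gives (4.3), because $(K^{-2})^{2/m}K^{1-2/m}=K^\beta$.

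For (4.4), fix $h$ and set $F_z=|F|^{m'(1+\vartheta(z))/2}\,F/|F|$, so that $F_0=F$. On $\{|\tau-h|<1/K\}$, estimate $T^zF_z$ in $L^2$ by (4.6) and in $L^\infty$ by (4.7). The three lines lemma gives the claimed $L^m$ bound at $z=0$.

General $V,W,F$ follow by approximation. For $F$ we use that (4.3) implies $R\tilde P_K:L^{m'}\to L^m$. ∎

**Corollary 4.3** (Estimates for a single frequency). *For $F\in L^{m'}$ and $G\in L^2$,*

$$
\|RP_KF\|_{S_K}\lesssim K^\beta\|P_KF\|_{S_K^*},\qquad\|RP_KG\|_{S_K}\lesssim K^{-3/m}\|P_KG\|_2,\tag{4.8}
$$

$$
\|RP_KF\|_\infty\lesssim K^{1-3/m}\|F\|_{Y_K^{m'}},\qquad\|RP_KG\|_\infty\lesssim\|P_KG\|_2.\tag{4.9}
$$

*Proof.* Let $\|V\|_{Y_K^\kappa}\le1$ and $T=V^{1/2}R\tilde P_K$. By (4.3), $T^*$ maps $L^2$ to $S_K$ with norm $\lesssim K^\beta$. Duality gives the first estimate.

The symbol of $\mathcal L$ has imaginary part $2\nu\xi$, so $R^*-R=4\nu\,\partial_\tau RR^*$. Therefore

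$$
TT^*=K^{-1}V^{1/2}(R^*-R)\tilde P_KV^{1/2}.
$$

This has norm $\lesssim K^{\beta-1}=K^{-6/m}$, which gives the second estimate. Both estimates in (4.9) follow from (4.2) and Hölder's inequality, using $m>4$ and $\nu>0$. ∎

## 5. Estimates for the good field

### 5.1. The bootstrap assumption

Let $G$ and $N$ satisfy the hypotheses of Proposition 3.2. Choose $M$ with $16\log N\le N/M<32\log N$, and put

$$
\mathcal E=c_N^2N^\gamma,\qquad\eta=\epsilon^{1/m}(\log N)^{-\alpha}.
$$

By (3.1) and (2.6),

$$
M^{-\gamma/m}\mathcal E^{1/m}\lesssim\eta,\qquad c_K\lesssim\eta\quad\text{for }M\le K\le4A^2N.\tag{5.1}
$$

Let $\mathbf S$ be the Banach space of $b\in L^m$ with spectrum in $\{|\xi|\ge M\}$ and

$$
\|b\|_{\mathbf S}:=\sup_{K\ge M}K^\alpha c_K^{-1}\|P_Kb\|_{S_K}<\infty .
$$

Estimates (4.8) and (2.6) give

$$
\|RP_{>M}G\|_{\mathbf S}\lesssim1,\qquad\|RP_{>M}F\|_{\mathbf S}\lesssim\sup_{K\ge M}K^{p\alpha}c_K^{-1}\|P_KF\|_{S_K^*}.\tag{5.2}
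$$

Fix $\theta\in[0,1]$, and let $\psi=\psi_\theta=R(\theta G-\psi^p)$ be as in Lemma 2.2. Put $U=P_{\le AN}\psi$. In Sections 5 and 6 we assume that

$$
\mathcal B(\theta):=\|P_{>N}\psi\|_{\mathbf S}+\mathcal E^{-1}\big(\|U\|_{Y^m}^m+\|U\|_m^m\big)\le B\tag{5.3}
$$

for some $B\ge1$. We take $\epsilon$ so small that $\epsilon^{1/m}B^{p+1}\ll1$ and $M\ge2$. Implicit constants do not depend on $B$, $\epsilon$, $N$ or $\theta$. Our goal is to show that $\mathcal B(\theta)\lesssim1$.

### 5.2. Products

Let $\mathcal G$ be the set of sums $a+b$ such that $\|b\|_{\mathbf S}\le1$, and $a\in L^m$ has spectrum in $\{|\xi|\le2AN\}$ and satisfies $\|a\|_{Y^m}^m\le\mathcal E$. By (5.3), we have $\psi=U+P_{>AN}\psi\in CB\,\mathcal G$.

**Lemma 5.1** (Product estimate). *Let $\|b\|_{\mathbf S}\le1$, let $g,g_2,\dots,g_p\in\mathcal G$, and let $K\ge M$. Then*

$$
\|b\|_{Y_K^m}\lesssim K^{-\alpha}c_K,\qquad\|g\|_{Y_K^m}\lesssim(\eta+c_K)K^{-\alpha}\lesssim\epsilon^{1/m}K^{-\alpha},\tag{5.4}
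$$

$$
\|P_K(b\,g_2\cdots g_p)\|_{S_K^*}\lesssim\epsilon^{1/m}K^{-p\alpha}c_K.\tag{5.5}
$$

*Proof.* By (2.5) and the choice of $\delta$,

$$
\|b\|_{Y_K^m}\lesssim\sum_{K'\ge M}\min\big(1,(K'/K)^{1/m}\big)(K')^{-\alpha}c_{K'}\lesssim K^{-\alpha}c_K .
$$

For the component $a$ of $g$, we have $K^\alpha\|a\|_{Y_K^m}\le K^{-\gamma/m}\mathcal E^{1/m}\lesssim\eta$. This proves (5.4).

Let $K'\ge M$. By (2.4) and (5.4),

$$
\|(P_{K'}b)\,g_2\cdots g_p\|_{S_K^*}\lesssim\big((\eta+c_K)(\eta+c_{K'})\big)^{\frac{p-1}2}K^{-p\alpha}\Big(\frac K{K'}\Big)^{\nu}c_{K'}.\tag{5.6}
$$

The sum of (5.6) over $K'\ge K/A$ is bounded by the right side of (5.5). For the remaining frequencies we distinguish two cases.

*Case 1: $K\le4A^2N$.* By (5.1) and (2.1), the sum over $M\le K'\le K$ is

$$
\lesssim\eta^{p-1}(\log N)^{\nu+\delta}K^{-p\alpha}c_K\le\epsilon^{1/m}K^{-p\alpha}c_K .
$$

*Case 2: $K>4A^2N$.* Split each of the $p$ factors using $P_{\le K/A}+P_{>K/A}$. The product of the low parts has spectrum in $\{|\xi|\le K/8\}$, so $P_K$ annihilates it. The projection $P_{>K/A}$ annihilates every component of type $a$. Each remaining term therefore has one factor that is bounded in $\mathbf S$ and has spectrum in $\{|\xi|\ge K/A\}$, and its other factors lie in $C\mathcal G$. Such terms were estimated above. ∎

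### 5.3. The analytic part of the solution

We remove from $\psi$ all the middle frequencies that are caused by the source or by the good field. What remains is driven only by $P_{\le M}\psi$.

**Lemma 5.2** (Decomposition). *We can write $\psi=w+b$, where $\|b\|_{\mathbf S}\lesssim B$ and*

$$
w=P_{\le M}U-\sum_{M<K\le N}RP_K(w^p).\tag{5.7}
$$

*Moreover, $\|w\|_{Y^m}\lesssim B\mathcal E^{1/m}$.*

*Proof.* Consider the map

$$
\Phi(b)=P_{>N}\psi+\sum_{M<K\le N}RP_K\big(\theta G-\psi^p+(\psi-b)^p\big).
$$

By (5.2) and (5.3), $\|\Phi(0)\|_{\mathbf S}\le C_1B$ for a constant $C_1$. By (5.2) and (5.5), $\Phi$ has Lipschitz constant $O(\epsilon^{1/m}B^{p-1})$ on the ball of radius $2C_1B$ in $\mathbf S$. Let $b$ be its fixed point, and put $w=\psi-b$. The equation $\psi=R(\theta G-\psi^p)$ gives (5.7).

In particular, $w$ has spectrum in $\{|\xi|\le2N\}$, so $w=P_{\le2N}(U-b)$. By (2.5) and (5.4),

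$$
\|P_{\le2N}b\|_{Y^m}\lesssim BN^{1/m-\alpha}c_N\le B\mathcal E^{1/m}.
$$

Together with (5.3), this proves the last assertion. ∎

**Proposition 5.3** (Exponentially small leakage). *For $K\ge N$ we have $\|P_K(w^p)\|_{m'}\lesssim N^{-3}$, and $P_K(w^p)=0$ for $K>4pN$.*

*Proof.* The second claim follows from the location of the spectrum of $w$. For the same reason, $w$ extends to an entire function of $\tau$.

For real $\sigma$, let $w^\sigma=w(\cdot+i\sigma,\cdot)$. This is the convolution of $w$ with a kernel that depends continuously on $\sigma$ in $L^1$. Hence $\sigma\mapsto w^\sigma$ is continuous in $Y^m$ and in $L^m$. Since the nonlinearity is a polynomial, (5.7) gives

$$
w^\sigma=(P_{\le M}U)^\sigma-\sum_{M<K\le N}RP_K\big((w^\sigma)^p\big).\tag{5.8}
$$

From now on let $|\sigma|\le1/M$. Then the kernel of the operator $f\mapsto(P_{\le M}f)^\sigma$ has $L^1$ norm $O(1)$.

**Step 1: The flux of $w^\sigma$.** For $2\le K\le N$, estimates (2.5) and (4.4) give

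$$
\|RP_KF\|_{Y^m}\lesssim K^{-4/m}(\log N)^{2/m}\|F\|_{Y^{m'}} .
$$

Put $n(\sigma)=M^{-\gamma/m}\|w^\sigma\|_{Y^m}$. From (5.8), (5.1) and $(p-1)\gamma=4$, we obtain

$$
n(\sigma)\lesssim B\eta+(\log N)^{2/m}n(\sigma)^p .
$$

Lemma 5.2 gives $n(0)\lesssim B\eta$. By (2.1),

$$
(\log N)^{2/m}(B\eta)^{p-1}=(B\epsilon^{1/m})^{p-1}(\log N)^{2/m-\beta}\ll1 .
$$

By continuity in $\sigma$, we conclude that $n(\sigma)\lesssim B\eta$ for all $|\sigma|\le1/M$.

**Step 2: The $L^m$ norm of $w^\sigma$.** Let $V=|w^\sigma|^{p-1}$. Then $\|V^{1/2}w^\sigma\|_2=\|w^\sigma\|_m^{m/2}$, and Step 1 gives

$$
K^\beta\|V\|_{Y_K^\kappa}\lesssim(M/K)^{4/m}(B\eta)^{p-1}.
$$

Multiply (5.8) by $V^{1/2}$ and apply (4.3) with $W=V$. This yields

$$
\|w^\sigma\|_m^{m/2}\lesssim\|w^\sigma\|_m^{m/2-1}\|U\|_m+(B\eta)^{p-1}\|w^\sigma\|_m^{m/2}.
$$

We absorb the last term and find $\|w^\sigma\|_m\lesssim\|U\|_m\le(B\mathcal E)^{1/m}\le N^{1/m}$. Hence $\|(w^\sigma)^p\|_{m'}\lesssim N$.

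**Step 3: High frequencies.** The Fourier transform of $(w^\sigma)^p$ is $e^{-\sigma\xi}$ times that of $w^p$. Treating the two signs of $\xi$ separately, we can write

$$
P_K(w^p)=k_+*(w^{1/M})^p+k_-*(w^{-1/M})^p .
$$

The symbols of $k_\pm$ are the two halves of the symbol of $P_K$, multiplied by $e^{-|\xi|/M}$. For $K\ge N$ they satisfy

$$
\|k_\pm\|_{L^1}\lesssim e^{-K/(4M)}\le N^{-4}.
$$

Step 2 now gives the claim. ∎

**Corollary 5.4** (Improved estimate for the good field). *We have $\|P_{>N}\psi\|_{\mathbf S}\lesssim1$.*

*Proof.* Write

$$
P_{>N}\psi=RP_{>N}\big(\theta G-(\psi^p-w^p)-w^p\big)
$$

and use (5.2). The source contributes $O(1)$. The difference $\psi^p-w^p=b\sum_{i=0}^{p-1}\psi^iw^{p-1-i}$ contributes $O(\epsilon^{1/m}B^p)$ by (5.5). The last term contributes $O(N^{-2})$ by Proposition 5.3, because $K^{p\alpha}c_K^{-1}\le K$. ∎

## 6. Energy estimates for the low frequencies

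Write $P=P_{\le AN}$. The function $U=P\psi$ solves

$$
\mathcal LU+U^p=\theta PG+\mathcal R,\qquad\mathcal R:=U^p-P(\psi^p).\tag{6.1}
$$

By (2.6), $\|PG\|_2^2\lesssim\mathcal E$.

### 6.1. The good field as a source

**Lemma 6.1** (Commutator estimate). *Let $f$ be a function on $\mathbb R\times\mathbb H^2$ with $|f|\le1$ and spectrum in $\{|\xi|\le N/2\}$. Let $Q$ be $\partial_\tau$ or the identity. Then*

$$
\Big|\iint f\,(QU)\,\mathcal R\Big|\lesssim\mathcal E .
$$

*Proof.* Let $\psi'=P_{\le N}\psi$ and $\psi''=P_{>N}\psi$, so that $U=\psi'+P\psi''$. The functions $\psi$, $U$, $\psi'$ and $N^{-1}Q\psi'$ lie in $CB\,\mathcal G$. By Corollary 5.4, $\|\psi''\|_{\mathbf S}\lesssim1$.

**Step 1: The contribution of $P\psi''$.** The function $Z=f\,QP\psi''$ has spectrum in $\{N/2\le|\xi|\le4AN\}$, and $\|Z\|_{S_N}\lesssim N^{1-\alpha}c_N$. Since $P(\psi'^{\,p})=\psi'^{\,p}$, we have

$$
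\mathcal R=(U^p-\psi'^{\,p})-P(\psi^p-\psi'^{\,p}).
$$

The first difference contains the factor $P\psi''$, and the second contains $\psi''$. So (5.5) gives $\|P_K\mathcal R\|_{S_K^*}\lesssim N^{-p\alpha}c_N$ for $N/2\le K\le4AN$. Therefore

$$
\Big|\iint Z\mathcal R\Big|\lesssim N^{1-m\alpha}c_N^2=\mathcal E .
$$

**Step 2: The contribution of $\psi'$.** The function $f\,Q\psi'$ has spectrum in $\{|\xi|\le3N\}$, where $P$ acts as the identity. Its pairing with $\mathcal R$ is therefore

$$
\iint f\,(Q\psi')\,(U^p-\psi^p)=-\sum_{i=0}^{p-1}\iint f\,(Q\psi')\,(P_{>AN}\psi)\,\psi^iU^{p-1-i}.
$$

Expand the factors $\psi=\psi'+\psi''$ and $U=\psi'+P\psi''$. The terms in which all these factors equal $\psi'$ vanish, because $3N+2(p-1)N<AN$.

Every other term is bounded by $\iint|Vb_1b_2|$. Here $b_1$ and $b_2$ have $\mathbf S$ norm $O(1)$ and spectrum in $\{|\xi|\ge N\}$, and $V$ is the product of $Q\psi'$ with $p-2$ elements of $CB\,\mathcal G$. By (5.4), $\|V\|_{Y_K^\kappa}\lesssim NK^{-\beta}$ for $K\ge N$. Hence (2.4) gives

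$$
\iint|Vb_1b_2|\lesssim N\Big(\sum_{K\ge N}K^{-\nu}c_K\Big)^2\lesssim N^{1-2\nu}c_N^2=\mathcal E .\qquad∎
$$

### 6.2. Integrated energy and flux

**Proposition 6.2** (Improved estimate for the low frequencies). *We have*

$$
\|\partial_\tau U\|_2^2+\|U\|_{L^2_\tau H^1}^2+\|U\|_m^m+\|U\|_{Y^m}^m\lesssim\mathcal E .
$$

*Proof.* By Lemma 2.2, all $\tau$-derivatives of $U$ lie in $L^2_\tau H^1$ and in $L^m$. This justifies the integrations by parts below.

**Step 1: The integrated estimate.** Pairing (6.1) with $\partial_\tau U$ and with $U$ gives

$$
2\nu\|\partial_\tau U\|_2^2=\iint(\theta PG+\mathcal R)\,\partial_\tau U,
$$

$$
\|DU\|_2^2+\nu^2\|U\|_2^2+\|U\|_m^m=\|\partial_\tau U\|_2^2+\iint(\theta PG+\mathcal R)\,U .
$$

Lemma 6.1 with $f=1$, together with the Cauchy–Schwarz inequality, bounds the first three terms in the statement.

**Step 2: The flux.** Choose a Schwartz function $\varrho\ge0$ with integral $1$ that is positive on $[-1,1]$ and has Fourier transform supported in $[-\frac12,\frac12]$. For a $1$-Lipschitz function $h$, put

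$$
f(\tau,\omega)=\int_{N(\tau-h(\omega))}^\infty\varrho(y)\,dy .
$$

Then $f$ satisfies the assumptions of Lemma 6.1. Pairing (6.1) with $f\,\partial_\tau U$ gives

$$
\begin{aligned}
&\iint N\varrho\big(N(\tau-h)\big)\Big[\tfrac12(\partial_\tau U)^2+\tfrac12|\nabla U|^2+\partial_\tau U\,\nabla h\cdot\nabla U+\tfrac1mU^m\Big]+2\nu\iint f(\partial_\tau U)^2\\
&\qquad=\iint f\,\partial_\tau U\,\Big(\theta PG+\mathcal R+\big(\tfrac14-\nu^2\big)U\Big).
\end{aligned}
$$

The bracket is at least $U^m/m$, since $|\nabla h|\le1$. The right side is $O(\mathcal E)$ by Step 1 and Lemma 6.1. Taking the supremum over $h$ gives $N\|U\|_{Y_N^m}^m\lesssim\mathcal E$, and (2.5) completes the proof. ∎

## 7. Global existence and late-time asymptotics

### 7.1. The a priori estimate

*Proof of Proposition 3.2.* **Step 1: Closing the bootstrap.** By Lemma 2.2, $\theta G-\psi_\theta^p$ depends continuously on $\theta$ in $L^2$. By (4.8) and $c_K\ge K^{-\delta}$, the operator $RP_{>N}$ is bounded from $L^2$ to $\mathbf S$. Using also (2.5), we see that $\mathcal B$ is finite and continuous on $[0,1]$. Clearly $\mathcal B(0)=0$.

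Corollary 5.4 and Proposition 6.2 show that $\mathcal B(\theta)\le B$ implies $\mathcal B(\theta)\le C_*$, where $C_*\ge1$ is independent of $B$. Take $B=2C_*$, and then fix $\epsilon$. By continuity, the conclusions of Sections 5 and 6 hold at $\theta=1$.

**Step 2: The $L^q$ norm.** Proposition 6.2, Bernstein's inequality in $\tau$ and Sobolev embedding on $\mathbb H^2$ give $\|U\|_q\lesssim_N1$.

Now let $K>AN$. By (5.4) and $c_K\ge K^{-\delta}$,

$$
\|\psi\|_{Y_K^m}\lesssim K^{-1/m}\mathcal E^{1/m}+K^{-\alpha}c_K\lesssim_NK^{-\alpha}c_K .
$$

Since $1-3/m-p\alpha=1-s$ and $c_K\le1$, the estimates (4.9) yield $\|P_K\psi\|_\infty\lesssim_NK^{1-s}c_K$. Corollary 5.4 gives $\|P_K\psi\|_m\lesssim K^{-\alpha}c_K$. Interpolating between these bounds, we obtain $\|P_K\psi\|_q\lesssim_Nc_K$.

The Littlewood–Paley inequality in $\tau$ now gives

$$
\|P_{>AN}\psi\|_q\lesssim_N\|(c_K)\|_{\ell^2}\lesssim1+\|G\|_{\mathcal N}.\qquad∎
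$$

### 7.2. Proof of the main theorem

*Proof of Theorem 3.1.* By time reversal, it suffices to consider $t\ge0$. In Steps 1–3 the data are supported in $\{|x|\le R_0\}$.

**Step 1: Converting the data into a source.** Mollifying, we obtain smooth data supported in $\{|x|\le R_0+1\}$ that converge to $(\varphi_0,\varphi_1)$ in $\mathcal H$. Let $\varphi^{(n)}$ be the corresponding global smooth solutions.

Choose a small $t_0\in(0,1)$ and a smooth function $\zeta(t)\in[0,1]$ with $\zeta=0$ for $t\le-t_0$ and $\zeta=1$ for $t\ge-t_0/2$. On $\{|t|\le2t_0\}$, solve

$$
(\partial_t^2-\Delta)y_n+\zeta^{p-1}y_n^p=0
$$

with the same data as $\varphi^{(n)}$ at $t=0$. By Proposition 2.1, if $t_0$ is small and $n$ is large, the $y_n$ exist and converge in $L^q$, and $(y_n,\partial_ty_n)$ converges in $C_t\mathcal H$.

Define a smooth function equal to $\varphi^{(n)}$ for $t\ge0$, to $\zeta y_n$ for $-t_0\le t\le0$, and to zero for $t\le-t_0$. It solves (1.1) with the source

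$$
g_n=2\zeta'\,\partial_ty_n+\zeta''y_n .
$$

Place the vertex of $\Gamma$ at $(-R_0-10,0)$. Then this function is supported in $\Gamma$, and the $g_n$ are supported in a fixed compact subset of $\Gamma$. In self-similar coordinates we obtain solutions $\psi^{(n)}$ of (2.2) that vanish in the past, with sources $G_n\in C_c^\infty$.

**Step 2: The sources converge in $\mathcal N$.** Let $\chi\in C_c^\infty(\Gamma\cap\{|t|<2t_0\})$ equal $1$ near the supports of the $g_n$. Put $\tilde y_n=\chi\,e^{(1-s)\tau}y_n$.

Convergence of $(y_n,\partial_ty_n)$ in $C_t\mathcal H$ implies convergence of $y_n$ in $H^s_{\mathrm{loc}}$ of spacetime. Hence $\tilde y_n$ converges in $H^s(\mathbb R\times\mathbb H^2)$. Next, $y_n^p$ converges in $L^{q/p}$, and $q/p\ge6/5$. By Sobolev embedding, $\mathcal L\tilde y_n$ converges in $H^{-1}(\mathbb R\times\mathbb H^2)$.

Let $\lambda\ge0$ be the spectral variable of $D$, and let $\Lambda=(1+\xi^2+\lambda^2)^{1/2}$. Considering separately the regions $\lambda\le4\langle\xi\rangle$ and $\lambda>4\langle\xi\rangle$, we have

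$$
\langle\xi\rangle^{s-1}\Lambda\lesssim\Lambda^s+\Lambda^{-1}\big|\lambda^2+(\nu+i\xi)^2\big| .
$$

Thus $\tilde y_n$ and its first derivatives converge in $H^{s-1}_\tau L^2$. The source $G_n$ is a fixed first-order operator with $C_c^\infty$ coefficients applied to $\tilde y_n$. Therefore $G_n$ converges in $\mathcal N$ to some $G$.

**Step 3: Compactly supported data.** The envelope of $G$ is square-summable over dyadic frequencies. Hence

$$
c_K\to0\qquad\text{and}\qquad\liminf_{N\to\infty}c_N^2\log N=0 .
$$

Choose $N\ge\epsilon^{-1}$ such that (3.1) holds for $G$ with $\epsilon/2$ in place of $\epsilon$. By continuity of the envelope, (3.1) holds for $G_n$ with this same $N$ for all large $n$. Proposition 3.2 then gives

$$
\limsup_{n\to\infty}\|\varphi^{(n)}\|_{L^q(\{t\ge0\})}\le\limsup_{n\to\infty}\|\psi^{(n)}\|_q<\infty .
$$

By continuous dependence, $\varphi\in L^q([0,T_+)\times\mathbb R^2)$. Proposition 2.1 shows that $\varphi$ is global and scatters.

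**Step 4: General data.** Suppose that $T_+<\infty$. Since $0<s<1$, multiplication by $\chi_0(|x|/R_1)$ is uniformly bounded on $\mathcal H$ and converges strongly to the identity as $R_1\to\infty$.

For large $R_1$, the data $(1-\chi_0(|x|/R_1))(\varphi_0,\varphi_1)$ are therefore small. Their solution lies in $L^q$ and agrees with $\varphi$ on $\{|x|>2R_1+t\}$.

Let $R_2=2R_1+2T_++1$. By Step 3, the solution with data $\chi_0(|x|/R_2)(\varphi_0,\varphi_1)$ also lies in $L^q$. It agrees with $\varphi$ on $\{|x|<R_2-t\}$.

These two regions cover $[0,T_+)\times\mathbb R^2$, so $\varphi$ lies in $L^q$ there. This contradicts Proposition 2.1. Continuous dependence follows from the same proposition, and part 1 is proved.

**Step 5: The late-time profile.** Compactly supported data in $\mathcal H$ also lie in $\dot H^{1/2}\times\dot H^{-1/2}$. Partition $[0,\infty)$ into finitely many intervals on which $\varphi$ is small in $L^q$. On each interval, use the $\dot H^{1/2}$ Strichartz estimate together with

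$$
\|\varphi^p\|_{L^{6/5}}\le\|\varphi\|_{L^q}^{p-1}\|\varphi\|_{L^6}.
$$

This gives $\varphi\in L^6$. Since $6<p<q$, it follows that $\varphi\in L^p$.

Let $\mathsf E=\frac1{2\pi}\mathbf 1_{t>|x|}(t^2-|x|^2)^{-1/2}$ be the retarded fundamental solution. For $t>0$ we have $\varphi=\mathsf E*\mathsf F$, where

$$
\mathsf F=\delta'(t)\varphi_0+\delta(t)\varphi_1-\mathbf 1_{t>0}\,\varphi^p
$$

and $\delta(t)$ is the Dirac mass. By homogeneity, $\lambda\varphi(\lambda\,\cdot)=\mathsf E*\big(\lambda^3\mathsf F(\lambda\,\cdot)\big)$.

The distributions $\lambda^3\mathsf F(\lambda\,\cdot)$ are supported in $\{t\ge0\}$. They converge to $\langle\varphi_1,1\rangle-\iint_{t>0}\varphi^p$ times the Dirac mass at the origin. Convolution with $\mathsf E$ is continuous on distributions supported in $\{t\ge0\}$, which completes the proof of part 2. ∎
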